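\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ji}{\langle}
\newcommand{\jd}{\rangle}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newtheorem*{TA}{Theorem A}

\begin{document}

\title[Zakharov-Kuznetsov equation]{Emission of Coherent Waves and Failure of Scattering for the Zakharov-Kuznetsov Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long time behavior of localized solutions of the two dimensional Zakharov-Kuznetsov equation. We prove that no nonzero localized solution scatters, however small it is. If the integral of the initial data is nonnegative, the solution emits a wave which carries negative energy, does not disperse, and travels to the right at positive speed. The proof combines a monotonicity formula for the energy, valid for all finite energy solutions, with a rigidity theorem for self-similar limits.
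\end{abstract}

\maketitle

\section{Introduction}

This article is devoted to the behavior, as $t\to\infty$, of real solutions of the initial value problem (IVP) for the two dimensional Zakharov-Kuznetsov (ZK) equation,
\begin{equation}\label{zk}
\begin{cases}
\p_tu+\p_x(\Delta u+u^2)=0,\qquad z=(x,y)\in\R^2,\ t\in\R,\\
u(0,z)=u_0(z).
\end{cases}
\end{equation}
Multiplying $u$ by $2$ gives the equally common form with nonlinearity $u\p_xu$.

The model describes ion-acoustic waves in a magnetized plasma \cite{ZK}, and its derivation from the Euler-Poisson system was made rigorous in \cite{LLS}. The flow preserves the quantities
\[
I=\int_{\R^2} u\,dz,\qquad M=\int_{\R^2} u^2\,dz,\qquad E=\int_{\R^2} e(u)\,dz,\qquad e(u)=\tfrac12|\nabla u|^2-\tfrac13u^3,
\]
the first one formally. The scaling
\begin{equation}\label{scaling}
u_\lambda(t,z)=\lambda^2u(\lambda^3t,\lambda z)
\end{equation}
maps solutions to solutions and leaves the $L^1$ norm unchanged. In particular, the solitary waves of small speed are small in $H^1$, but they are not small in $L^1$. Global well-posedness is due to Faminskii \cite{F} in $H^1(\R^2)$ and to Kinoshita \cite{Ki} in $L^2(\R^2)$.

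A basic question is how far the linear group $V(t)=e^{-t\p_x\Delta}$ governs the nonlinear flow. On bounded time intervals, Linares, Pastor and Drumond Silva \cite{LPS} showed that, for suitable weighted data, the Duhamel term is smoother than $V(t)u_0$. They deduced dispersive blow-up in the sense of Bona and Saut \cite{BS}: singularities appear which are created by the linear part alone. On unbounded time intervals the question becomes that of scattering. One asks whether there is $u_+$ such that
\begin{equation}\label{scatter}
\lim_{t\to\infty}\|u(t)-V(t)u_+\|_{L^2}=0.
\end{equation}

For higher powers in the plane, small localized solutions do scatter. This was proved by Farah, Linares and Pastor \cite{FLP} for $\p_x(u^{k+1})$ with $k\ge3$, and by Anjolras \cite{A} and Correia and Kinoshita \cite{CK} for $k=2$. For the quadratic nonlinearity, Herr and Kinoshita \cite{HK} obtained small data scattering in dimension $d\ge5$. Segata solved the final state problem for \eqref{zk} with small asymptotic states \cite{S1}, and later in dimension three \cite{S2}. For the IVP \eqref{zk} itself, Mendez, Mu\~noz, Poblete and Pozo established local decay along a sequence of times.

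\begin{TA}[\cite{MMPP}]
Let $u_0\in L^2(\R^2)$, $1/3<r<3$ and $0<b<2/(3+r)$. Then
\[
\liminf_{t\to\infty}\int_{|x|<t^b,\ |y|<t^{br}}u^2(t,z)\,dz=0.
\]
\end{TA}

To our knowledge, the literature leaves open whether small localized solutions of \eqref{zk} scatter, or even decay in some $L^p$ norm (see the discussions in \cite{MMPP,CK}). Our goal is to answer both questions in the negative. We call $u_0$ \emph{localized} if
\begin{equation}\label{loc}
u_0\in H^1(\R^2)\cap L^1(\R^2)\qquad\text{and}\qquad x_+^2\,\nabla u_0\in L^2(\R^2),
\end{equation}
where $x_+=\max\{x,0\}$. Every Schwartz function is localized.

\begin{theorem}\label{main1}
Let $u_0\ne0$ be localized, and let $u$ be the solution of the IVP \eqref{zk}. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] There are $c,\kappa>0$ and, for every large $t$, a point $z(t)=(x(t),y(t))$ such that
\[
x(t)\ge ct\qquad\text{and}\qquad\int_{|z-z(t)|\le1}u^2(t,z)\,dz\ge\kappa .
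\]
\item[(b)] One has $\int u_0\,dz<0$ and, for every $\varepsilon>0$,
\[
\lim_{T\to\infty}\frac1{\log T}\int_1^T\int_{|y|\ge\varepsilon t}u^2(t,z)\,dz\,\frac{dt}t=0.
\]
\end{enumerate}
In particular, if $\int u_0\,dz\ge0$, then {\rm (a)} holds and $\liminf_{t\to\infty}\|u(t)\|_{L^p}>0$ for all $p\in[2,\infty]$.
\end{theorem}

In case (b) the whole mass stays close to the $x$-axis, in the sense of logarithmic density in time. A free wave can satisfy neither (a) nor (b), and we obtain the following.

\begin{corollary}\label{main2}
If $u_0\neq0$ is localized, there is no $u_+\in L^2(\R^2)$ for which \eqref{scatter} holds.
\end{corollary}

\begin{remark}
There is no condition on the size of $u_0$. For every nonzero $f\in C_c^\infty(\R^2)$ and every $\epsilon\ne0$, the solution with data $\epsilon f$ fails to scatter, and for at least one sign of $\epsilon$ it satisfies {\rm (a)}. Hence small data scattering is false in every normed space of data containing such an $f$. Also, the nonzero scattering solutions of \cite{S1} violate \eqref{loc} at every time. For the KP-II equation, by contrast, scattering of all real Schwartz data has been obtained in \cite{Ch}.
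\end{remark}

\begin{remark}
For the Korteweg-de Vries (KdV) equation, nonzero data with nonnegative integral produce a soliton. The reason is inverse scattering: the associated Schr\"odinger operator has a bound state \cite{Si}. Theorem \ref{main1} gives the same threshold for a non-integrable equation in the plane. The proof shows that the emitted wave has negative energy, see \eqref{negative}. We do not prove that it converges to solitary waves, and we do not know whether {\rm (b)} can occur without {\rm (a)}.
\end{remark}

The main tool is a sign property of the energy flux. Let
\[
F=\Delta u+u^2,\qquad J(u)=\tfrac12F^2+F\,\p_x^2u,\qquad \D(u)=|\nabla^2u|^2+u^4 .
\]
Up to total derivatives, $J(u)$ is the rate at which energy crosses a vertical line from right to left. It is not pointwise nonnegative, but its integral is coercive.

\begin{theorem}\label{main3}
There is $c_0>0$ such that, for every real $u\in H^2(\R^2)$,
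\begin{equation}\label{flux}
\int_{\R^2}J(u)\,dz\ge c_0\int_{\R^2}\D(u)\,dz .
\end{equation}
Moreover, every solution of \eqref{zk} with $u_0\in H^1(\R^2)$ satisfies
\begin{equation}\label{morawetz}
\int_0^T\int_{|x|\le a}\D(u)\,dz\,dt\le C(\|u_0\|_{H^1})\,\big(a+Ta^{-4}\big),\qquad a\ge1,\ T>0.
\end{equation}
\end{theorem}

Thus the time average of $\int_{|x|\le a}\D(u)\,dz$ over $[0,T]$ tends to zero whenever $a=o(T)$. Weighted identities of this kind go back to Kato \cite{Ka}. They give monotonicity formulas near solitons, where the solution is small in the transition region of the weight; see Martel and Merle \cite{MM} for generalized KdV and C\^ote, Mu\~noz, Pilod and Simpson \cite{CMPS} for ZK. Tao \cite{T} found a monotonicity formula for large solutions of defocusing generalized KdV equations. Inequality \eqref{flux} requires no smallness. To prove it we subtract from $u$ the positive solution of a logistic equation, and then use integral identities in the spirit of Gidas and Spruck \cite{GS}.

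Let us describe the proof of Theorem \ref{main1}. By \eqref{flux}, the energy contained in a wedge which opens to the right is nonincreasing, up to a small explicit correction. If the corrected energy ever becomes negative, it stays negative, and this leads to (a). Otherwise we get a scale invariant $L^4$ bound on the right. The test function method \cite{MiP}, applied to a weighted version of $I$ as in \cite{MMPP}, turns it into a local $L^2$ bound for $u_\lambda$ which is uniform in $\lambda\ge1$. We then average $u_\lambda^2$ with respect to $d\lambda/\lambda$ and obtain a nonzero self-similar measure $\nu$, which is the source in a linear equation. The last step is to show that $\nu$ lives on the $x$-axis. For this we test against a product of two squared Airy functions, which is a nonnegative free wave with exactly the critical homogeneity. That squared eigenfunctions solve the linearized KdV flow is classical \cite{GGKM}.

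Section \ref{prelim} collects notation and linear estimates. Section \ref{rigid} contains the rigidity result for self-similar measures. Theorem \ref{main3} and the monotonicity formula are proved in Section \ref{mono}, and Theorem \ref{main1} and Corollary \ref{main2} in Section \ref{final}.

\section{Notation and Preliminary Estimates}\label{prelim}

We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. The frequency variable is $\zeta=(\xi,\eta)$. We set $L=\p_t+\p_x\Delta$ and $\omega(\zeta)=\xi^3+\xi\eta^2$, so that $V(t)$ has symbol $e^{it\omega}$. We fix an even function $\theta\in C_c^\infty(-2,2)$ with $0\le\theta\le1$ and $\theta=1$ on $[-1,1]$. Dilations and boxes are denoted by
\[
\Lambda_\lambda(t,z)=(\lambda^3t,\lambda z),\qquad \B_R=[0,R^3]\times\{|z|\le R\}.
\]

We need two families of free waves. The first consists of packets with frequencies near the line $\xi=0$. Let $\mathcal A$ be a bounded subset of $C_c^\infty(\{\eta\ne0\})$; in particular, all supports lie in a fixed compact set. For $a\in\mathcal A$ and $\delta>0$ put
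\[
\Phi_a(\tau,X,Y)=\int e^{i(X\xi+Y\eta+\tau(\xi\eta^2+\delta^2\xi^3))}a(\xi,\eta)\,d\xi\,d\eta .
\]
The function $\Phi_a(\delta t,\delta x,y)$ is annihilated by $L$.

\begin{lemma}\label{packet}
Let $\tau\ge0$ and $N=1+\tau+|X|+|Y|$. Uniformly in $a\in\mathcal A$ and in small $\delta$,
\[
|\Phi_a|\lesssim N^{-10}+N^{-1}\mathbf 1_\Gamma,\qquad \Gamma=\{\tau\ge1,\ C^{-1}\tau\le|X|\le C\tau,\ |Y|\le C\tau\}.
\]
\end{lemma}

\begin{proof}
On the support of $a$, the function $\xi\eta^2+\delta^2\xi^3$ has $\xi$-derivative comparable to $1$. Its Hessian determinant $12\delta^2\xi^2-4\eta^2$ is bounded away from zero. Use stationary phase in $\Gamma$, and integrate by parts outside $\Gamma$.
\end{proof}

For the second family we use the variables of Gr\"unrock and Herr \cite{GH},
\[
x'=4^{-1/3}(x+\sqrt3\,y),\qquad y'=4^{-1/3}(x-\sqrt3\,y).
\]
In the dual variables $(\xi',\eta')$ one has $\omega=\xi'^3+\eta'^3$.

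\begin{lemma}\label{airy}
There is a function $h$, homogeneous of degree $-1$, smooth off the lines $\eta=\pm\sqrt3\,\xi$, and with $|h|=|\xi'\eta'|^{-1/2}$, such that the tempered distribution
\[
\psi(t,z)=\int e^{i(z\cdot\zeta+t\omega(\zeta))}h(\zeta)\,d\zeta
\]
is a function satisfying $0\le\psi\lesssim|x'y'|^{-1/2}$ for $t\ge0$, and $\psi\circ\Lambda_\lambda=\lambda^{-1}\psi$. For each $t>0$, $\psi(t)$ is bounded by $Ct^{-1/3}$ and is positive almost everywhere. Moreover, $\psi$ is continuous on $\{t>0\}$.
\end{lemma}

\begin{proof}
We have $\int e^{i(\rho^3+(\sigma-\rho)^3)/3}d\rho=e^{i\sigma^3/12}e^{i\frac\pi4\operatorname{sgn}\sigma}\sqrt{\pi/|\sigma|}$. Squaring the Airy integral therefore gives, with $c>0$,
\[
g(t,s):=\int e^{i(s\sigma+t\sigma^3)}e^{i\frac\pi4\operatorname{sgn}\sigma}|\sigma|^{-1/2}d\sigma=c\,t^{-1/6}\operatorname{Ai}^2\big(s/(12t)^{1/3}\big),\qquad t>0.
\]
Also $g(0,s)=2\sqrt{\pi/|s|}\,\mathbf 1_{s<0}$. Take $h=e^{i\frac\pi4(\operatorname{sgn}\xi'+\operatorname{sgn}\eta')}|\xi'\eta'|^{-1/2}$. Then $\psi$ is a positive multiple of $g(t,x')g(t,y')$. The claims follow because $\operatorname{Ai}^2(s)\lesssim(1+|s|)^{-1/2}$ and the zeros of $\operatorname{Ai}$ are isolated.
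\end{proof}

\subsection{Additional Tools}
We use the following result of Faminskii \cite{F}. For each integer $m\ge1$ and $u_0\in H^m(\R^2)$, the IVP \eqref{zk} has a global solution $u\in C(\R:H^m(\R^2))$, which depends continuously on $u_0$ on bounded time intervals. The conservation of $M$ and $E$ and the Gagliardo-Nirenberg inequality
\begin{equation}\label{gn}
\|f\|_{L^3}^3\lesssim\|f\|_{L^2}^2\|\nabla f\|_{L^2}
\end{equation}
bound $u(t)$ in $H^1$ uniformly in time. Identities below are derived for smooth solutions, and their integrated consequences extend to $H^1$ by approximation.

\begin{lemma}\label{mass}
If $u_0\in H^1(\R^2)$, $R\ge1$ and $t\ge0$, then
\[
\Big|\int\big(u^2(t,z)-u_0^2(z)\big)\,\theta(|z|/R)\,dz\Big|\le C(\|u_0\|_{H^1})\,\frac tR .
\]
\end{lemma}

\begin{proof}
Take $\chi=\theta(|z|/R)$ in Kato's identity
\[
\frac d{dt}\int u^2\chi=\int\Big(\tfrac43u^3-3u_x^2-u_y^2\Big)\chi_x-2\int u_xu_y\chi_y+\int u^2\Delta\chi_x .\qedhere
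\]
\end{proof}

\section{Linear rigidity}\label{rigid}

In this section we classify the objects that will arise as averaged scaling limits. We call $\{t=0,\ y=0\}$ the \emph{axis}.

\begin{proposition}\label{liouville}
Let $I\in\R$, let $U\in L^2_{\rm loc}([0,\infty)\times\R^2)$, and let $\nu$ be a nonnegative Radon measure on $[0,\infty)\times\R^2$. Assume that
\begin{equation}\label{hyp}
\nu(\Lambda_\lambda S)=\lambda\,\nu(S)\quad\text{for all Borel $S$ and $\lambda>0$},\qquad U^2\,dt\,dz\le\nu,
\end{equation}
and that, for all $\varphi\in C_c^\infty(\R^3)$,
\begin{equation}\label{weak}
\int_0^\infty\!\!\int U\,L\varphi\,dz\,dt+\int\p_x\varphi\,d\nu+I\varphi(0,0)=0.
\end{equation}
Then $U=0$, and there are $a_\pm\ge0$ with $a_+-a_-=I$ such that
\begin{equation}\label{axis}
\nu=\delta_0(t)\,\delta_0(y)\,(a_-\mathbf 1_{x<0}+a_+\mathbf 1_{x>0})\,dx .
\end{equation}
\end{proposition}

By homogeneity, the restriction of $\nu$ to the axis has the form \eqref{axis}. It contributes $(a_--a_+)\varphi(0,0)$ to \eqref{weak}. We subtract it from $\nu$ and replace $I$ by $I+a_--a_+$, which preserves the hypotheses. \emph{For the rest of this section we assume that $\nu$ gives no mass to the axis.} We have to show that $I=0$, $U=0$ and $\nu=0$.

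From \eqref{hyp} we get $\int f\,d\nu=\lambda\int f\circ\Lambda_\lambda\,d\nu$ and $\nu(\B_R)=R\,\nu(\B_1)$. We also get
\begin{equation}\label{gamma}
\int_0^{\epsilon R^3}\!\!\int_{|z|\le2R}U^2\,dz\,dt\le R\,\gamma(\epsilon),\qquad \gamma(\epsilon):=\nu(\{0<t\le\epsilon,\ |z|\le2\}),
\end{equation}
and $\gamma(\epsilon)\to0$ as $\epsilon\to0$. Let $\Theta_R=\theta(t/R^3)\theta(|z|/R)$. If $\varphi$ is smooth and $L\varphi=0$, then \eqref{weak} applied to $\Theta_R\varphi$ reads
\begin{equation}\label{cut}
\int\Theta_R\,\p_x\varphi\,d\nu+I\varphi(0,0)=-\int\varphi\,\p_x\Theta_R\,d\nu-\int_0^\infty\!\!\int U\,[L,\Theta_R]\varphi\,dz\,dt .
\end{equation}
The integrands are supported in $\B_{2R}$, and
\begin{equation}\label{comm}
|[L,\Theta_R]\varphi|\lesssim R^{-3}\mathbf 1_{t\ge R^3}|\varphi|+\mathbf 1_{|z|\ge R}\sum_{j=0}^2R^{j-3}|\nabla^j\varphi| .
\end{equation}

\subsection{Frequencies near $\xi=0$}

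\begin{lemma}\label{small}
For $\mathcal A$ as in Lemma \ref{packet},
\[
A(\delta):=\sup_{a\in\mathcal A}\ \delta\int|\Phi_a(\delta t,\delta x,y)|\,d\nu\longrightarrow0\qquad\text{as }\delta\to0.
\]
\end{lemma}

\begin{proof}
By homogeneity with $\lambda=1/\delta$, the quantity under the supremum equals $\int|\Phi_a(t/\delta^2,x,y/\delta)|\,d\nu$. We apply Lemma \ref{packet}. The term $N^{-10}$ is at most $(1+t+|z|)^{-10}\in L^1(\nu)$, and it tends to zero pointwise off the axis. So its integral tends to zero. The term $N^{-1}\mathbf 1_\Gamma$ contributes at most
\begin{multline*}
\sum_{j\ge0}2^{-j}\nu\big(\{2^j\le t/\delta^2<2^{j+1},\ |z|\le C2^j\}\big)\\
=\sum_{j\ge0}\nu\big(\{4^{-j}\le t/\delta^2<2\cdot4^{-j},\ |z|\le C\}\big)\le\nu\big(\{0<t<2\delta^2,\ |z|\le C\}\big),
\end{multline*}
which also tends to zero.
\end{proof}

We now show that $I=0$. Fix $a\in C_c^\infty(\{\eta\neq0\})$ with $\int a=1$, fix a small $\delta$, and take $\varphi=\Phi_a(\delta t,\delta x,y)$ in \eqref{cut}. Since $|\varphi|\lesssim_\delta|z|^{-1}$, the first term on the right is $O(R^{-1})$. The norms $\|\nabla^j\varphi(t)\|_{L^2}$ do not depend on $t$. By Lemma \ref{packet}, $\nabla^j\varphi=O(t^{-10})$ when $|z|\le2R$ and $t\ge C_\delta R$. Hence, by \eqref{gamma} and \eqref{comm}, the second term on the right is at most a multiple of
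\[
R^{-1}\cdot R^{1/2}\cdot\big(R\,\gamma(C_\delta R^{-2})\big)^{1/2}+o(1)=o(1).
\]
Letting $R\to\infty$ we find
\[
I=-\delta\int\Phi_{i\xi a}(\delta t,\delta x,y)\,d\nu .
\]
Letting $\delta\to0$, Lemma \ref{small} gives $I=0$.

\subsection{The positive free wave}
We would like to take $\p_x\varphi=\psi$ in \eqref{cut}, with $\psi$ from Lemma \ref{airy}. To do so we remove the high frequencies, the low frequencies, and the frequencies near $\xi=0$.

Choose a Schwartz function $\mu\ge0$ on $\R^2$ with $\int\mu=1$ and $\widehat\mu\in C_c^\infty$. Choose $\beta\in C_c^\infty(\R^2)$ equal to $1$ on the support of $\widehat\mu$. Let $R=2^n$, and let $r$ range over $1,2,4,\dots,R/2$. Set
\[
b_r(\zeta)=\widehat\mu(\zeta)\big(\beta(r\zeta)-\beta(2r\zeta)\big),\qquad m_\delta(\zeta)=\theta\big(\xi/(\delta\eta)\big).
\]
Then $|\zeta|\sim1/r$ on the support of $b_r$, and $\sum_rb_r=\widehat\mu\,(1-\beta(R\,\cdot))$. Write $\psi[b]$ for the free wave obtained from $\psi$ by replacing $h$ with $bh$, and define
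\[
q_r=\psi[b_rm_\delta],\qquad\varphi_r=\psi\Big[\frac{b_r(1-m_\delta)}{i\xi}\Big],\qquad\varphi=\sum_r\varphi_r .
\]
With convolution in $z$, we have
\begin{equation}\label{split}
\p_x\varphi=\mu*\psi-\psi[\widehat\mu\,\beta(R\,\cdot)]-\sum_rq_r .
\end{equation}

The second term on the right is bounded by $\int_{|\zeta|\lesssim1/R}|h|\lesssim1/R$. Its integral against $\Theta_R\,d\nu$ is therefore $O(1)$. In $q_r$ we substitute $\zeta=(\delta\tilde\xi,\tilde\eta)/r$ and get
\[
q_r=r^{-1}\delta\,\Phi_{a}(\delta t/r^3,\delta x/r,y/r).
\]
Since $h$ is smooth near the line $\xi=0$ away from the origin, the amplitude $a$ stays in a fixed bounded subset of $C_c^\infty(\{\eta\ne0\})$ for all $r$ and all small $\delta$. By homogeneity, $\int|q_r|\,d\nu\le A(\delta)$ for each of the $n$ values of $r$.

\begin{lemma}\label{errors}
For fixed $\delta$ and this choice of $\varphi$, the right-hand side of \eqref{cut} is $o(n)$ as $n\to\infty$.
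\end{lemma}

\begin{proof}
Constants may depend on $\delta$, and $0\le j\le2$. The function $\varphi_r(t)$ is the convolution of $\psi(t)$ with a kernel $r^{-1}K_r(z/r)$, where the $K_r$ form a bounded set of Schwartz functions. So Lemma \ref{airy} gives
\begin{equation}\label{ptw1}
|\nabla^j\varphi_r|\lesssim r^{1-j}(r+|x'|)^{-1/2}(r+|y'|)^{-1/2},\qquad t\ge0.
\end{equation}
For a large constant $C_1$ we also have
\begin{equation}\label{ptw2}
|\nabla^j\varphi_r|\lesssim r^{-j}\,\frac{r^3}t\qquad\text{if }|z|\le2R,\ t\ge C_1Rr^2 .
\end{equation}
To see this, split the Fourier integral smoothly into a part where $|\xi'|\sim1/r$ and a part where $|\eta'|\sim1/r$. In the first part the symbol is smooth in $\xi'$, its $L^1$ norm is $O(r^{-j})$, and the $\xi'$-derivative of the phase is $x'+3t\xi'^2\gtrsim t/r^2$. One integration by parts in $\xi'$ gives \eqref{ptw2}. The second part is symmetric.

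On the annulus $\Omega_R=\{R\le|z|\le2R\}$, one of $|x'|,|y'|$ is comparable to $R$. Then \eqref{ptw1} gives $|\varphi|\lesssim\sum_r(r/R)^{1/2}\lesssim1$ there. Hence $\int|\varphi\,\p_x\Theta_R|\,d\nu=O(1)$.

For $t\ge R^3$ and $|z|\le2R$, \eqref{ptw2} applies to all but boundedly many $r$, and $|\varphi_r|\lesssim1$ always. So $|\varphi|\lesssim1$ there too. The first term in \eqref{comm} thus has norm $O(R^{-1/2})$ in $L^2(\B_{2R})$, while $U$ has norm $O(R^{1/2})$. Their pairing is $O(1)$.

For the second term in \eqref{comm}, we use \eqref{ptw1} when $t\le C_1Rr^2$ and \eqref{ptw2} otherwise. This gives
\[
R^{j-3}\|\nabla^j\varphi_r(t)\|_{L^2(\Omega_R)}\lesssim\frac{\sqrt n}{Rr}\min\Big\{1,\frac{Rr^2}t\Big\}.
\]
Here $\sqrt n$ bounds the $L^2(\Omega_R)$ norm of $R^{-1/2}(1+\min\{|x'|,|y'|\})^{-1/2}$. Summing over $r$,
\[
\Big(R^{j-3}\|\nabla^j\varphi(t)\|_{L^2(\Omega_R)}\Big)^2\lesssim\frac n{R\,(R+t)} .
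\]
Split the time interval $[0,2R^3]$ at $\epsilon R^3$. By the Cauchy-Schwarz inequality and \eqref{gamma}, the pairing with $U$ is at most a multiple of
\[
\gamma(\epsilon)^{1/2}\,n+\big(n\log(2/\epsilon)\big)^{1/2}.
\]
Divide by $n$, let $n\to\infty$, and then let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{liouville}]
We know that $I=0$. From \eqref{cut}, \eqref{split} and Lemma \ref{errors},
\begin{equation}\label{upper}
\limsup_{n\to\infty}\frac1n\int\Theta_R\,(\mu*\psi)\,d\nu\le A(\delta).
\end{equation}
Let $P\subset(1/8,1)\times\R^2$ be compact. For dyadic $r$ the sets $\Lambda_rP$ are disjoint, and $\Theta_R=1$ on those with $r\le R/C_P$. With $\mu_r=r^2\mu(r\,\cdot)$, homogeneity gives
\[
\int_{\Lambda_rP}\mu*\psi\,d\nu=\int_P\mu_r*\psi\,d\nu\longrightarrow\int_P\psi\,d\nu\qquad\text{as }r\to\infty.
\]
Since $\mu*\psi\ge0$ everywhere on $\{t\ge0\}$, the left-hand side of \eqref{upper} is at least $\int_P\psi\,d\nu$. Letting $\delta\to0$ we get $\int_P\psi\,d\nu=0$. By scaling, $\psi\,d\nu=0$ on $\{t>0\}$. Since $U^2\,dt\,dz\le\nu$ and $\psi>0$ almost everywhere, $U=0$.

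Now \eqref{weak} says that $\p_x\nu=0$, that is, $\nu=dx\otimes m$ for a Radon measure $m$ in $(t,y)$. By \eqref{hyp}, $m(\{t\le\lambda^3,\ |y|\le\lambda\})$ does not depend on $\lambda>0$. So $m$ is carried by the origin and $\nu$ is carried by the axis. Therefore $\nu=0$.
\end{proof}

\section{Proof of the monotonicity of the energy}\label{mono}

\subsection{The flux inequality}
In this subsection $\|\cdot\|$ and $\ji\cdot,\cdot\jd$ are the norm and inner product of $L^2$, and $\p_1=\p_x$, $\p_2=\p_y$.

\begin{lemma}\label{torus}
There is an absolute constant $c>0$ such that every smooth real function $u$ on a square torus of any size satisfies
\begin{equation}\label{key}
\|F\|^2+2\ji F,\p_x^2u\jd\ge c\,\|F\|^2,\qquad F=\Delta u+u^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\p_xF=(\Delta+2u)\p_xu$, we have
\[
N:=-\ji F,\p_x^2u\jd=\ji(\Delta+2u)\p_xu,\p_xu\jd .
\]
If $-\Delta-2u\ge0$, then $N\le0$ and we are done. Otherwise the logistic equation
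\[
\Delta v+2uv=v^2
\]
has a smooth solution $v>0$. Indeed, a small multiple of the positive ground state of $-\Delta-2u$ is a subsolution, and a large constant is a supersolution. Put $k=v-u$. Then
\begin{equation}\label{vk}
\Delta v=2kv-v^2,\qquad F=k^2-\Delta k .
\end{equation}

\emph{Step 1: a spectral representation.} The operator $T\phi=\phi+v^{-3}\operatorname{div}(v^2\nabla\phi)$ is self-adjoint in $L^2(v^3dz)$. It satisfies $T\le1$ and $(\Delta+2u)(v\phi)=v^2T\phi$. Let $f_j=\p_jv/v$. Differentiating the logistic equation gives $(\Delta+2u)\p_jv=2v\,\p_jk$. Hence
\[
\p_jk=\tfrac12v\,Tf_j,\qquad\p_ju=\tfrac12v\,(2-T)f_j .
\]
Let $\sigma_j$ be the spectral measure of $f_j$ for $T$, which lives on $(-\infty,1]$. Then
\begin{equation}\label{moments}
\begin{aligned}
S_j&:=\int v(\p_jv)^2=\int d\sigma_j,& Z_j&:=\int v\,\p_jk\,\p_jv=\frac12\int s\,d\sigma_j,\\
G_j&:=\int v(\p_jk)^2=\frac14\int s^2\,d\sigma_j,\quad& D_j&:=\int v^2|\nabla f_j|^2=\int(1-s)\,d\sigma_j,
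\end{aligned}
\end{equation}
and
\begin{equation}\label{N}
N=\frac14\int s(2-s)^2\,d\sigma_1 .
\end{equation}
We write $S=S_1+S_2$, $Z=Z_1+Z_2$ and $G=G_1+G_2$.

\emph{Step 2: integral identities.} Let $a=kv$, $b=v^2$ and $e_j=v\,\p_jf_j$. Then $\|e_j\|^2\le D_j$ and $\Delta v=2a-b$. We claim that
\begin{gather}
\ji F,a\jd=\tfrac12\|a\|^2+G,\qquad\ji F,b\jd=\|a\|^2+2Z,\label{id1}\\
\ji e_j,b\jd=-3S_j,\qquad\ji e_1+e_2,a\jd=4\|a\|^2-2\ji a,b\jd+Z,\label{id2}\\
\|b\|^2-2\ji a,b\jd-2S=0.\label{id3}
\end{gather}
The first identity follows from \eqref{vk} and
\[
-\int kv\,\Delta k=G-\frac12\int k^2\Delta v=G-\int k^3v+\frac12\|a\|^2 .
\]
For the fourth, note that $e_1+e_2=\Delta v-|\nabla v|^2/v$ and $\ji a,\Delta v\jd=-Z-\int k|\nabla v|^2$. These give $\ji e_1+e_2,a\jd=2\ji a,\Delta v\jd+Z$. The other three come from one integration by parts in $\int v^2\Delta k$, $\int v^3\p_jf_j$ and $\int v^2\Delta v$.

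\emph{Step 3: completing squares.} All decimals below are exact. By \eqref{id1},
\begin{equation}\label{sq1}
\begin{aligned}
\|F\|^2={}&\|F-a+0.185\,b\|^2+2G-0.74\,Z\\
&-0.37\|a\|^2+0.37\ji a,b\jd-0.034225\|b\|^2 .
\end{aligned}
\end{equation}
Next we expand
\[
\|e_1-0.05\,a+0.238\,b\|^2+0.2\,\|e_2-0.25\,a+0.375\,b\|^2\ge0 .
\]
The terms $\ji e_1,a\jd$ and $\ji e_2,a\jd$ both have coefficient $-0.1$. So \eqref{id2} and $\|e_j\|^2\le D_j$ give
\begin{equation}\label{sq2}
\begin{aligned}
0\ge{}&-D_1-0.2\,D_2+1.428\,S_1+0.45\,S_2+0.1\,Z\\
&+0.385\|a\|^2-0.1387\ji a,b\jd-0.084769\|b\|^2 .
\end{aligned}
\end{equation}
Add \eqref{sq1}, \eqref{sq2} and $0.121$ times \eqref{id3}. Using \eqref{moments} and \eqref{N} we obtain
\[
\|F\|^2-2N\ge\|F-a+0.185\,b\|^2+q(a,b)+\int p_1\,d\sigma_1+\int p_2\,d\sigma_2,
\]
where
\begin{align*}
q(a,b)&=0.015\|a\|^2-0.0107\ji a,b\jd+0.002006\|b\|^2,\\
p_1(s)&=0.186-1.32\,s+2.5\,s^2-0.5\,s^3\\
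&=(1.7\,s^2-0.975\,s+0.141)+0.5\,(1-s)(s-0.3)^2,\\
p_2(s)&=0.5\,s^2-0.12\,s+0.008 .
\end{align*}
The three discriminants are negative:
\begin{gather*}
0.0107^2=0.00011449<0.00012036=4\,(0.015)(0.002006),\\
0.975^2=0.950625<0.9588=4\,(1.7)(0.141),\\
0.12^2=0.0144<0.016=4\,(0.5)(0.008).
\end{gather*}
Thus $p_1,p_2\ge0$ on $(-\infty,1]$, and $q(a,b)\gtrsim\|a\|^2+\|b\|^2$. Since
\[
\|F\|\le\|F-a+0.185\,b\|+\|a\|+\|b\|,
\]
inequality \eqref{key} follows.
\end{proof}

\begin{proof}[Proof of \eqref{flux}]
By density we may take $u\in C_c^\infty(\R^2)$ and regard it as a function on a large torus. Adding \eqref{key} to the same inequality in the variable $y$ gives $\|F\|^2+\ji F,\Delta u\jd\ge0$. Applied to $\tau u$, this says that
\[
2\|\Delta u\|^2+3\tau\ji\Delta u,u^2\jd+\tau^2\|u^2\|^2\ge0\qquad\text{for all }\tau\in\R .
\]
Hence $|\ji\Delta u,u^2\jd|\le\frac{\sqrt8}3\|\Delta u\|\,\|u^2\|$, and so $\|F\|^2\ge(1-\frac{\sqrt8}3)\int\D(u)$. The left-hand side of \eqref{key} is $2\int J(u)$, which proves \eqref{flux}.
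\end{proof}

\subsection{Localized energy}
Let $W$ vanish on $(-\infty,1]$, equal $1$ on $[2,\infty)$, and satisfy $W'(s)=c_W(s-1)^8(2-s)^8$ on $[1,2]$. Let $\ell=\ell(t,y)\ge1$ be a $C^2$ function with $\ell_t$ bounded and $|\ell_y|\le\delta_0\le1$. Define
\[
w=W(x/\ell),\qquad d=\frac{(x-\ell)_+(2\ell-x)_+}\ell,\qquad\rho=\p_xw=c_W\,d^{\,8}\ell^{-9}.
\]
The function $d$ is Lipschitz in $z$ with an absolute constant, and $d\le\ell$. On $\{d>0\}$ we have
\begin{equation}\label{weight}
|\nabla\rho|\lesssim\rho/d,\qquad|w_y|\le2\delta_0\,\rho,\qquad w_t=-(x/\ell)\,\ell_t\,\rho .
\end{equation}

\begin{proposition}\label{local}
There are absolute constants $\delta_0,c_1,C>0$ such that every $H^1$ solution of \eqref{zk} satisfies, for $t_1<t_2$,
\begin{equation}\label{localineq}
\Big[\int e(u)\,w\Big]_{t_1}^{t_2}+c_1\int_{t_1}^{t_2}\!\!\int\D(u)\,\rho\le\int_{t_1}^{t_2}\!\!\int\big(e(u)\,w_t+Cu^2d^{-4}\rho\big).
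\end{equation}
\end{proposition}

\begin{proof}
By approximation and weak lower semicontinuity we may assume that $u$ is smooth. From $u_t=-F_x$ we get $\p_te(u)=\operatorname{div}(u_t\nabla u)+\frac12\p_x(F^2)$. Therefore
\begin{equation}\label{energyid}
\frac d{dt}\int e(u)\,w=\int e(u)\,w_t-\int J(u)\,\rho-\int Fu_{xy}\,w_y-\int F\,\nabla u\cdot\nabla\rho .
\end{equation}

We localize \eqref{flux} by averaging over discs. Let $\epsilon>0$ be small. Let $B$ be a disc of radius $r$, and let $B'$ be the concentric disc of radius $(1-\epsilon)r$. Recall the interpolation inequality
\begin{equation}\label{interp}
r^{-2}\int_B|\nabla u|^2\le\epsilon'\int_B|\nabla^2u|^2+C_{\epsilon'}\,r^{-4}\int_Bu^2,\qquad\epsilon'>0.
\end{equation}
Apply \eqref{flux} to $\chi u$, where $\chi\in C_c^\infty(B)$, $0\le\chi\le1$ and $\chi=1$ on $B'$. We have $|J|\lesssim\D$ pointwise, and
\[
\D(\chi u)\le C\,\D(u)+C_\epsilon\big(r^{-2}|\nabla u|^2+r^{-4}u^2\big).
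\]
Together with \eqref{interp}, this gives
\begin{equation}\label{disc}
\int_BJ(u)\ge\frac{c_0}2\int_B\D(u)-C\int_{B\setminus B'}\D(u)-C_\epsilon\,r^{-4}\int_Bu^2,
\end{equation}
with $C$ independent of $\epsilon$.

For each center $z_0$ with $d(z_0)>0$, take $r=\epsilon\,d(z_0)$. On this disc, $d$ and $\rho$ differ from their values at $z_0$ by factors $1+O(\epsilon)$. Hence, for every $z$,
\[
\int\mathbf 1_B(z)\frac{\rho(z_0)}{|B|}\,dz_0=(1+O(\epsilon))\rho(z),\qquad\int\mathbf 1_{B\setminus B'}(z)\frac{\rho(z_0)}{|B|}\,dz_0=O(\epsilon)\rho(z).
\]
Multiply \eqref{disc} and \eqref{interp} by $\rho(z_0)/|B|$, integrate in $z_0$, and fix $\epsilon$ small. We obtain
\begin{align*}
\int J(u)\,\rho&\ge\frac{c_0}4\int\D(u)\,\rho-C\int u^2d^{-4}\rho,\\
\int|\nabla u|^2d^{-2}\rho&\le\epsilon'\int\D(u)\,\rho+C_{\epsilon'}\int u^2d^{-4}\rho\qquad\text{for every }\epsilon'>0.
\end{align*}
By \eqref{weight}, the last two terms in \eqref{energyid} are bounded by
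\[
C\delta_0\int\D(u)\,\rho+C\Big(\int\D(u)\,\rho\Big)^{1/2}\Big(\int|\nabla u|^2d^{-2}\rho\Big)^{1/2}.
\]
Choosing $\delta_0$ and $\epsilon'$ small gives \eqref{localineq}.
\end{proof}

\begin{proof}[Proof of \eqref{morawetz}]
Take $\ell=4a$ and translate the weight by $-6a$ in $x$. Then $w_t=0$, $\rho\gtrsim1/a$ on $\{|x|\le a\}$, and $d^{-4}\rho\lesssim a^{-5}$. The estimate follows from \eqref{localineq} and the $H^1$ bound. This completes the proof of Theorem \ref{main3}.
\end{proof}

We now choose weights that are also localized in $y$. For $R\ge1$ and $t\ge0$ let
\[
\ell_R=\big(R^3+t+\delta_0^3|y|^3\big)^{1/3},\qquad w_R=W(x/\ell_R).
\]

\begin{corollary}\label{wedge}
There is an absolute constant $C_2$ such that, for every $H^1$ solution, the function
\[
\E_R(t)=\int e(u(t))\,w_R(t)\,dz+C_2(R^3+t)^{-4/3}
\]
satisfies
\begin{equation}\label{monot}
\E_R(t_2)+\frac{c_1}2\int_{t_1}^{t_2}\!\!\int u^4\,\p_xw_R\le\E_R(t_1),\qquad0\le t_1\le t_2 .
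\end{equation}
\end{corollary}

\begin{proof}
Here $\ell_t=\ell^{-2}/3$, so $w_t\le0$ and $e(u)\,w_t\le C|u|^3\ell^{-2}\rho$. By Young's inequality, the integrand on the right of \eqref{localineq} is at most
\[
\frac{c_1}2u^4\rho+C\big(\ell^{-8}+d^{-8}\big)\rho\le\frac{c_1}2u^4\rho+C\ell^{-9}\mathbf 1_{\ell<x<2\ell}.
\]
The integral of the last term in $z$ is $C\int\ell^{-8}dy=C'(R^3+t)^{-7/3}$. Integrating in time gives \eqref{monot}.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{final}

Constants may now depend on $u_0$. We distinguish two cases, according to the sign of $\E_R$.

\subsection{The case of negative energy}
Suppose that $\E_R(t_0)=-3\kappa_0<0$ for some $R\ge1$ and $t_0\ge0$. We prove (a).

Let $A$ be large and $c$ small, to be chosen. Apply \eqref{morawetz} with $a=AcT$. For every large $T$ it provides $t_1\in[T/2,T]$ such that $\int_{|x|\le AcT}u^4(t_1)\le CAc$. By the Cauchy-Schwarz inequality,
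\[
\int_{|x|\le AcT}|u(t_1)|^3\le C(Ac)^{1/2}.
\]
The derivative of $w_R$ with respect to $R^3$ is $-(x/\ell_R)W'(x/\ell_R)/(3\ell_R^3)$, which lies between $-Cx^{-3}$ and $0$. Hence, for $cT\ge R$ and $x>0$,
\[
0\le w_R-w_{cT}\le\min\{1,C(cT/x)^3\}.
\]
Both weights vanish for $x\le0$. Since $-e(u)\le|u|^3/3$ and $\E_R(t_1)\le-3\kappa_0$, we find
\[
\E_{cT}(t_1)\le\E_R(t_1)+\frac13\int|u(t_1)|^3(w_R-w_{cT})\le-3\kappa_0+C(Ac)^{1/2}+CA^{-3}.
\]
Fix $A$ and then $c$ so that the right-hand side is at most $-\kappa_0$. Applying \eqref{monot} to $\E_{cT}$ on $[t_1,T]$ gives
\begin{equation}\label{negative}
\int e(u(T))\,w_{cT}(T)\,dz\le-\kappa_0\qquad\text{for all large }T.
\end{equation}

The weight is supported in $\{x\ge cT\}$, so $\int_{x\ge cT}|u(T)|^3\ge3\kappa_0$. Tile this half-plane by unit squares $Q$. On each of them $\int_Q|u|^3\lesssim\|u\|_{L^2(Q)}\|u\|_{H^1(Q)}^2$. Summing, we find a square with $\|u(T)\|_{L^2(Q)}\gtrsim\kappa_0$. We take its center as $z(T)$, and (a) follows.

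\subsection{The case of nonnegative energy}
Suppose now that $\E_R(t)\ge0$ for all $R\ge1$ and $t\ge0$. We prove (b).

\smallskip
\emph{Step 1: an $L^4$ bound on the right.} By \eqref{loc} we have $\|\nabla u_0\|_{L^2(x>R)}\lesssim R^{-2}$. Hardy's inequality gives
\[
\|u_0\|_{L^2(x>R)}\le2\|(x-R)\p_xu_0\|_{L^2(x>R)}\lesssim R^{-1}.
\]
With \eqref{gn} on a half-plane we conclude that $\E_R(0)\lesssim R^{-4}$. Then \eqref{monot} yields
\[
\int_0^\infty\!\!\int u^4\,\p_xw_R\lesssim R^{-4}.
\]
Let $K=[0,2]\times[3,4]\times[-2,2]$, $\lambda\ge1$ and $R^3=9\lambda^3$. On $\Lambda_\lambda K$ we have $9\lambda^3\le\ell_R^3\le19\lambda^3$. Thus $1.1\le x/\ell_R\le1.95$ and $\p_xw_R\gtrsim1/\lambda$ there. In terms of the rescaled solutions \eqref{scaling}, we have shown that
\begin{equation}\label{L4}
\int_Ku_\lambda^4\,dz\,dt\lesssim1,\qquad\lambda\ge1 .
\end{equation}

\emph{Step 2: an $L^2$ bound near the origin.} For every $\varphi\in C_c^4(\R^3)$,
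\begin{equation}\label{weaku}
\int_0^\infty\!\!\int\big(u_\lambda L\varphi+u_\lambda^2\,\p_x\varphi\big)\,dz\,dt+\int u_0(z)\,\varphi(0,z/\lambda)\,dz=0.
\end{equation}
Take
\[
\varphi=\theta(t)^5\theta(y)^5(x+2)_+^5\,\chi(x),
\]
with $\chi$ smooth, $\chi=1$ for $x\le3$ and $\chi=0$ for $x\ge4$. For $x\le3$ we have $|L\varphi|^2\lesssim\p_x\varphi$. The part of the support where $x\ge3$ and $t\ge0$ lies in $K$. Let $X=\int_0^\infty\!\int_{x\le3}u_\lambda^2\,\p_x\varphi$, which is finite. Then \eqref{weaku}, \eqref{L4} and $u_0\in L^1$ give $X\lesssim X^{1/2}+1$, so $X\lesssim1$.

Set $\nu_\lambda=u_\lambda^2\,dt\,dz$. A change of variables shows that
\begin{equation}\label{nuscale}
\nu_\lambda(S)=\frac1\lambda\int_{\Lambda_\lambda S}u^2\,dz\,dt,\qquad\nu_\lambda(\Lambda_\sigma S)=\sigma\,\nu_{\sigma\lambda}(S).
\end{equation}
Since $\p_x\varphi\ge1$ on $\B_1$, we have proved that
\begin{equation}\label{L2}
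\nu_\lambda(\B_R)\lesssim R,\qquad\lambda,R\ge1 .
\end{equation}
In the other direction, Lemma \ref{mass} shows that $\int_{|z|\le\lambda}u^2(t)\ge M/2$ for $0\le t\le c\lambda$, if $c$ is small and $\lambda$ is large. Since $M>0$, it follows that
\begin{equation}\label{lower}
\liminf_{\lambda\to\infty}\nu_\lambda(\B_1)>0.
\end{equation}

\emph{Step 3: the averaged limit.} Define
\[
\nu^N=\frac1{\log N}\int_1^N\nu_\lambda\,\frac{d\lambda}\lambda,\qquad U^N=\frac1{\log N}\int_1^Nu_\lambda\,\frac{d\lambda}\lambda .
\]
Jensen's inequality gives $(U^N)^2\,dt\,dz\le\nu^N$. By \eqref{L2}, every sequence $N\to\infty$ has a subsequence along which $\nu^N\to\nu$ vaguely and $U^N\to U$ weakly in $L^2_{\rm loc}([0,\infty)\times\R^2)$. Lower semicontinuity gives $U^2\,dt\,dz\le\nu$.

For fixed $\sigma\ge1$, replacing $\nu_\lambda$ by $\nu_{\sigma\lambda}$ changes the average by $O(1/\log N)$ on compact sets. So \eqref{nuscale} implies that $\nu$ satisfies \eqref{hyp}. The last term in \eqref{weaku} tends to $I\varphi(0,0)$ as $\lambda\to\infty$, where $I=\int u_0$. Hence \eqref{weak} holds as well.

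By Proposition \ref{liouville}, $\nu$ has the form \eqref{axis}. By \eqref{L4}, the densities of $\nu^N$ are bounded in $L^2(K)$. So $\nu$ is absolutely continuous on $[0,2)\times(3,4)\times(-2,2)$, which forces $a_+=0$. Since $\B_1$ is compact, \eqref{lower} gives $\nu(\B_1)>0$. Therefore
\[
I=-a_-<0 .
\]

\emph{Step 4: concentration near the $x$-axis.} Fix $\varepsilon,b>0$. The compact set $P=\{0\le t\le1,\ |y|\ge\varepsilon,\ |z|\le2b\}$ misses the axis. So it is null for every limit $\nu$, and $\nu^N(P)\to0$ as $N\to\infty$. Let
\[
m(t)=\int_{|y|\ge\varepsilon t,\ |z|\le bt}u^2(t,z)\,dz .
\]
For $\lambda\ge2$, \eqref{nuscale} gives $\nu_\lambda(P)\ge\lambda^{-1}\int_\lambda^{2\lambda}m(t)\,dt$. Integrating in $\lambda$,
\[
\frac1{\log N}\int_4^Nm(t)\,\frac{dt}t\le\nu^N(P)\longrightarrow0 .
\]
Finally, Lemma \ref{mass} with $R=bt/2$ gives $\limsup_{t\to\infty}\int_{|z|\ge bt}u^2(t)\lesssim1/b$. Letting $b\to\infty$ we obtain (b). The proof of Theorem \ref{main1} is complete. \qed

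\begin{proof}[Proof of Corollary \ref{main2}]
Suppose that \eqref{scatter} holds. Then $\|u_+\|_{L^2}=\|u_0\|_{L^2}>0$. The functions $f$ with $\widehat f\in C_c^\infty(\{\xi\eta\ne0\})$ are dense in $L^2$. For each of them $\|V(t)f\|_{L^\infty}\lesssim t^{-2/3}$, because the kernel of $V(t)$ is a product of Airy kernels. Approximating $u_+$, we get
\[
\sup_{z_0}\int_{|z-z_0|\le1}u^2(t,z)\,dz\longrightarrow0,
\]
which excludes (a).

Now fix such an $f$ with $\|f-u_+\|_{L^2}\le\frac14\|u_0\|_{L^2}$. If $\varepsilon$ is small and $|y|\le\varepsilon t$, then
\[
|\p_\eta(z\cdot\zeta+t\omega)|=|y+2t\xi\eta|\gtrsim t
\]
on the support of $\widehat f$. Integrating by parts in $\eta$, and in $\xi$ when $|x|\gg t$, we see that $\|V(t)f\|_{L^2(|y|\le\varepsilon t)}\to0$. Hence
\[
\liminf_{t\to\infty}\|u(t)\|_{L^2(|y|\ge\varepsilon t)}\ge\tfrac12\|u_0\|_{L^2},
\]
which excludes (b). This contradicts Theorem \ref{main1}.
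\end{proof}

\end{document}
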